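# The Torelli group of a closed nonorientable surface is finitely generated except in genus four

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Torelli group of the closed nonorientable surface of genus $g$ is finitely generated if and only if $g\ne4$. This answers a question of Hirose and Kobayashi.

## 1. Introduction

Let $N_g$ be the connected sum of $g$ projective planes and $\mathcal M(N_g)$ its mapping class group. The *Torelli group* $\mathcal I(N_g)$ is the kernel of the action of $\mathcal M(N_g)$ on $H_1(N_g;\mathbb Z)$.

**Previous results.** For closed orientable surfaces, the Torelli group is finitely generated in genus at least 3 (Johnson [J]) but not in genus 2 (McCullough–Miller [MM]). Much stronger finiteness results are now known in that setting [EH, CEP, Ga].

For nonorientable surfaces, Szepietowski [Sz] found a finite generating set for the level 2 subgroup, and Hirose–Sato [HS] found a minimal one. Kobayashi [K2] studied higher levels. These subgroups all have finite index.

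For the Torelli group, the best known result is an infinite generating set, due to Hirose–Kobayashi [HK] and extended to surfaces with boundary in [K1]. The introduction of [HK] raises the question of finite generation. To my knowledge it has remained open for every $g\ge4$, even for the abelianization.

**Theorem.** *The group $\mathcal I(N_g)$ is finitely generated for every $g\ge5$. The group $\mathcal I(N_4)$ is not finitely generated.*

For $g\le3$ the group is finite, so this settles every genus. The proof does not give an explicit generating set.

**Method.** The key idea of [Sz] is to work with whole pushing subgroups. One shows that a candidate subgroup is normalized by the standard generators of $\mathcal M(N_g)$, and then that it contains a normal generating set.

We use this idea in Section 7, with a candidate subgroup defined by a finiteness property. Section 6 uses the chains of curves cobounding crosscaps from [Sz, Lemma 3.6], and Section 8 runs a Euclidean algorithm with crosscap slides. The overall plan is to control transvections first and then use bounded products. It is a nonabelian counterpart of Gaifullin's approach to homology [Ga].

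## 2. Conventions and quoted results

Write $N=N_g$, $\mathcal M=\mathcal M(N)$ and $\mathcal I=\mathcal I(N)$. We abbreviate "finitely generated" to f.g. Superscripts on surfaces count boundary circles, and mapping classes fix the boundary pointwise. Put
$$V=H_1(N;\mathbb Z)/\text{torsion},\qquad n=\operatorname{rank}V=g-1,\qquad k=g-2.$$
Let $\rho:\mathcal M\to GL(V)$ be the action and let $\mathcal J=\ker\rho$. Since $\mathcal I$ has finite index in $\mathcal J$, one is f.g. if and only if the other is.

As in [Sz], $\alpha_i$ is the core of the $i$-th crosscap, and $\alpha_I$ is the standard curve through the crosscaps indexed by $I$. The classes $[\alpha_1],\dots,[\alpha_{g-1}]$ form a basis of $V$.

A cooriented closed 1-submanifold is *dual* to a class $\phi\in V^*=H^1(N;\mathbb Z)$. If a curve $c$ is dual to $\phi$, the Dehn twist $T_c$ acts by $x\mapsto x\pm\phi(x)[c]$. A two-sided curve is *ordinary* if its complement is connected and nonorientable. Equivalently, its dual class is primitive and is not congruent to $w_1(N)$ modulo 2. We call such classes ordinary too.

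We use freely the Birman exact sequences and the finite generation of mapping class groups of compact surfaces with marked points (see [Ko]). We also use the following results.

**(F1)** [MP; Sz, §4] The group $\rho(\mathcal M)$ contains the level 2 congruence subgroup of $GL(V)$. That subgroup is generated by the diagonal sign changes and the squares of elementary matrices. For $g=3$, the map $\rho$ is an isomorphism.

**(F2)** [Sz, Theorem 3.1, after Chillingworth] For $g\ge4$, the group $\mathcal M$ is generated by the twists about the curves $\alpha_{\{i,i+1\}}$ and $\alpha_{\{1,2,3,4\}}$, and by a crosscap slide supported near $\alpha_1\cup\alpha_{\{1,2\}}$.

**(F3)** [HK, Theorem 1.1] For $g\ge5$, the group $\mathcal I$ is generated by twists about boundaries of one-holed Klein bottles and by bounding pair maps of two-holed tori. In both cases the subsurface has nonorientable complement.

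**(F4)** Let $B$ be a f.g. group and $\chi:B\to\mathbb R$ a nonzero homomorphism. Call $t\in B$ *living* if $\chi(t)\neq0$. Call a subgroup $K$ *$\chi$-closed* if $x\in K$ whenever $xtx^{-1}\in K$ for some living $t\in K$. Such a subgroup contains the centralizer of each of its living elements. It equals $B$ if it contains a normal subgroup with a living element.

*Let $[B,B]\le B_0\le B$. Suppose that for every nonzero $\chi$ vanishing on $B_0$, some living element lies in no proper $\chi$-closed subgroup. Then $B_0$ is f.g.*

To see this, consider finite sequences $x_1,x_2,\dots$ that start with the given element and in which each later $x_i$ satisfies $[x_j,x_i]\in\langle x_1,\dots,x_{i-1}\rangle$ for some living $x_j$ with $j<i$. The terms of all such sequences form a $\chi$-closed subgroup, so one such sequence generates $B$. By [EH, Proposition 2.4(b)], $\chi$ lies in the Bieri–Neumann–Strebel invariant of $B$. Now [BNS, Theorem B1] shows that $B_0$ is f.g. Both results are restated in [CEP, §2].

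**In Sections 3–9 we assume $g\ge5$, so that $k\ge3$.**

## 3. Good subgroups of $GL(V)$

For subsets $X,H\subset\mathcal M$, write $X^H=\{hxh^{-1}:x\in X,\ h\in H\}$.

- A set is **small** if it lies in a f.g. subgroup of $\mathcal J$.
- A subgroup $H\le\mathcal M$ is **thin** if $H\cap\mathcal J$ is small.
- A subset $H\subset\mathcal M$ is **tame** if $X^H$ is small for every small $X$.
- A subgroup $A\le GL(V)$ is **good** if every f.g. subgroup of $\rho^{-1}(A)$ is thin.

Finite sets and small sets are tame. So are finite unions and finite products of tame sets. A subgroup of $\mathcal J$ with a small subgroup of finite index is small.

We will show that the stabilizer of a suitable hyperplane of $V$ is good and has f.g. preimage in $\mathcal M$. This preimage contains $\mathcal J$, so $\mathcal J$ will be small, that is, f.g.

**Lemma 3.1.**

1. *Subgroups and finite-index overgroups of good groups are good.*
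2. *A f.g. subgroup of $\mathcal M$ with good image is tame.*
3. *If $H$ is thin and $f^H$ is small for every $f\in\mathcal I$, then $\rho(H)$ is good.*
4. *If $A$ and $U$ are good, $U$ is unipotent, and $A$ normalizes $U$, then $AU$ is good.*

*Proof.* (1) This holds because finite-index subgroups of f.g. groups are f.g.

(2) Let $H$ be such a subgroup and let $E\le\mathcal J$ be f.g. Then $E^H\subset\langle H,E\rangle\cap\mathcal J$, which is small.

(3) Let $H'\le\mathcal JH$ be f.g. Its finite-index subgroup $H'\cap\mathcal IH$ is f.g., so it lies in $\langle X^H\rangle H$ for some finite $X\subset\mathcal I$. This group meets $\mathcal J$ in the small group $\langle X^H\rangle(H\cap\mathcal J)$.

(4) By (1), we may replace $A$ and $U$ by their intersections with the level 2 subgroup. Then both lie in $\rho(\mathcal M)$.

Unipotent subgroups of $GL(V)$ are f.g. Hence any f.g. subgroup of $\rho^{-1}(AU)$ lies in a group $\langle H,P\rangle$, where $H$ and $P$ are f.g., $\rho(H)\le A$ and $\rho(P)=U$. After enlarging $P$, we may assume $\rho(H\cap P)=\rho(H)\cap U$.

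Let $S$ be a finite symmetric generating set of $H$. The group $P'=\langle P,\ s^{-1}Ps:s\in S\rangle$ is f.g. with image $U$. So $X=P'\cap\mathcal J$ is small, and $P'=XP$. By (2), $E=\langle X^H\rangle$ is small.

For $h\in H$, $p\in P$ and $s\in S$ we have
$$hps=hs\,(s^{-1}ps)\in hsXP\subset EHP.$$
Thus $EHP$ is stable under right multiplication by $S$ and by $P$, so it contains $\langle H,P\rangle$.

If $hp\in\mathcal J$, then $\rho(h)\in U$, and so $h\in(H\cap\mathcal J)(H\cap P)$. Therefore $EHP\cap\mathcal J\subset E(H\cap\mathcal J)(P\cap\mathcal J)$, which is small. ∎

## 4. Pushing the two sides of a curve

Let $c$ be an ordinary curve, dual to $\phi$. Cutting $N$ along $c$ gives $S\cong N_k^2$. Capping $S$ with two discs, centred at $p$ and $q$, gives $\widehat S\cong N_k$.

Let $\mathcal M_c$ be the image of $\mathcal M(S)$ in $\mathcal M$. Let $\mathcal F_c\trianglelefteq\mathcal M_c$ be the image of
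$$\widetilde{\mathcal F}=\ker\big(\mathcal M(S)\to\mathcal M(\widehat S)\big).$$
This *pushing group* is f.g. It acts trivially on the successive quotients of $0\subset\mathbb Z[c]\subset\ker\phi\subset V$, so its image is unipotent. The class $[c]$ is primitive, since some two-sided curve meets $c$ once. Hence $\rho(\mathcal F_c)/\langle\rho(T_c)\rangle$ is abelian.

**Proposition 4.1.** *The group $\mathcal F_c\cap\mathcal J$ is f.g.*

*Proof.* Let $\Sigma\to\widehat S$ be the orientation cover, with deck involution $\iota$. The quotient of $\widetilde{\mathcal F}$ by the two central boundary twists is the group of pure two-strand braids whose strands are both two-sided. This is
$$B=\pi_1\{(x,y)\in\Sigma\times\Sigma:\ y\ne x,\ y\ne\iota x\}.$$
Let $B_0$ be the kernel of $B\to\rho(\mathcal F_c)/\langle\rho(T_c)\rangle$. It contains $[B,B]$. The kernel of $\widetilde{\mathcal F}\to GL(V)$ maps onto $B_0$ with f.g. abelian kernel. So it suffices to show that $B_0$ is f.g.

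Choose a disc in $\widehat S$ that contains both caps and corresponds to a one-holed torus in $N$. Lift $p$ and $q$ to one lift of this disc. Pushing the disc along a two-sided loop acts trivially on $V$.

The kernel of $B\to\pi_1(\Sigma\times\Sigma)$ is normally generated by the meridians of the two removed surfaces. These are twists about separating curves of $N$, so they lie in $B_0$. Consequently $B\to B/B_0$ factors through $H_1(\Sigma)^2$ modulo the diagonal. Every nonzero character vanishing on $B_0$ therefore has the form
$$\chi=\xi(\text{first strand})-\xi(\text{second strand}),\qquad 0\ne\xi\in H^1(\Sigma;\mathbb R).$$
We verify the hypothesis of (F4). In doing so we may move the base point. Let $F_p,F_q\trianglelefteq B$ be the subgroups in which only $p$, respectively only $q$, moves.

Represent $\widehat S$ as a sphere with $k$ crosscaps on the equator, and put $p$ and $q$ at the poles. Let $x_i$ and $y_i$ be the loops from $p$ and from $q$ through the $i$-th crosscap. Then $x_i\cap y_j=\emptyset$ for $i\neq j$. The group $F_p$ is the even subgroup of the free group on the $x_i$, so it is generated by the products $x_ix_l$.

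*Case 1: $\xi+\iota^*\xi\neq0$.* This class is the pullback of a nonzero $\eta\in H^1(\widehat S;\mathbb R)$. A crosscap slide changes a pair of values $(\eta(x_i),\eta(x_j))$ to $(-\eta(x_i),\eta(x_j)+2\eta(x_i))$. So we can choose the model with every $\eta(x_i)\ne0$. Then all $x_i^2$ and $y_j^2$ are living.

Let $K$ be a $\chi$-closed subgroup containing $x_1^2$. Since $k\geq3$ and $x_i^2$ commutes with $y_j^2$ for $i\ne j$, the group $K$ contains all these squares. Each $x_ix_l$ commutes with some $y_j^2$. Hence $F_p\le K$, and $K=B$.

*Case 2: $\iota^*\xi=-\xi$.* Now $\xi$ vanishes on every $x_i^2$, so it is nonzero on some $x_ix_j$ with $i<j$. This gives an ordinary curve $a\subset\widehat S$ with a lift $\tilde a$ such that $\xi(\tilde a)\ne0$. Choose a two-sided curve $b$ meeting $a$ once, and let $\tilde b$ be its lift meeting $\tilde a$. Replacing $b$ by $T_a(b)$ if necessary, we have $\xi(\tilde b)\neq0$. The curve $b$ is also ordinary.

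After the coordinate change $y\mapsto\iota y$, we have
$$\chi=\xi(\text{first strand})+\xi(\text{second strand}).$$
Take the base point $(\tilde p,\tilde q)$ with $\tilde p=\tilde a\cap\tilde b$ and with $\tilde q$ nearby, off both curves. Let $a_p,b_p$ be the pushes of $p$ along $a,b$. Let $a_q,b_q$ be the pushes of $q$ along parallel copies. Let $\tau$ be the full twist of the two nearby points.

Let $K$ be a $\chi$-closed subgroup containing $a_q$. We obtain the following elements of $K$ in turn.

- It contains $a_p$, which commutes with $a_q$.
- It contains $\tau$, which commutes with the living element $a_pa_q$.
- It contains $b_q$. Indeed, pushing $q$ once around in the appropriate direction changes $a$ only by a short finger around $q$. So one of $b_q^{\pm1}$ conjugates $a_p$ into $\langle a_p,\tau\rangle$.
- It contains the pushes of $q$ along all loops in $\Sigma\setminus(\tilde a\cup\iota\tilde a)$, since these commute with $a_p$.

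The surface $\Sigma\setminus(\tilde a\cup\iota\tilde a)$ is connected. The loop $b_q$ crosses the arc $\tilde a\setminus\tilde p$ once and misses $\iota\tilde a$. Therefore $K$ contains $\pi_1(\Sigma\setminus(\tilde p\cup\iota\tilde a),\tilde q)$.

Since $b_q\in K$, the same argument shows that $K$ contains $\pi_1(\Sigma\setminus(\tilde p\cup\iota\tilde b),\tilde q)$. These two open subsurfaces have connected intersection, and their union is $\Sigma\setminus\{\tilde p,\iota\tilde p\}$. By van Kampen's theorem $F_q\le K$, so $K=B$. ∎

## 5. Curves dual to a fixed class

For primitive $\phi\in V^*$, let $\mathcal C_\phi$ be the graph whose vertices are the isotopy classes of curves dual to $\phi$. Edges join disjoint curves. The next result is an analogue of a theorem of Putman for orientable surfaces [P]; see also [HM].

**Proposition 5.1.** *The graph $\mathcal C_\phi$ is nonempty and connected.*

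*Proof.* A *cycle* is a cooriented closed 1-submanifold dual to $\phi$. Inessential components are allowed. Cycles are regular fibres of maps $N\to S^1$ in one homotopy class. By considering a generic homotopy, any two cycles are related by isotopies, births and deaths of small circles, and *saddles*.

A saddle $z\mapsto z_e$ is surgery along an arc $e$ whose two ends both lie on the positive side of $z$, or both on the negative side. We call it a positive or negative *merge* if it joins distinct components.

A *slide* replaces a component by its band sum with $\partial Z$, where $Z\subset N\setminus z$ is a connected subsurface with one boundary circle. Equivalently, the old and new components cobound a connected subsurface missing the other components. Every saddle is a merge, the inverse of a merge, or a slide over a Möbius band.

Every disconnected cycle has a merge. Otherwise each vertex of its directed dual graph has at most one incoming and one outgoing edge. The graph is then a path, which forces $\phi=0$, or a directed circuit, whose length divides $\phi$. In particular $\mathcal C_\phi\ne\emptyset$.

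For connected $z$, let $[z]$ be its component in $\mathcal C_\phi$. We prove the following by induction on the number $r$ of components of $z$.

**(a)** If $r>1$, then $[z_e]$ does not depend on the merge $e$. We define $[z]=[z_e]$.

**(b)** Slides preserve $[z]$.

For $r=1$, (b) is clear. For $r>1$, (b) follows from (a) and induction, by choosing a merge disjoint from $Z$ and the band.

For (a), it suffices to compare disjoint merges $e,e'$. Indeed, a merge does not separate its complementary region, so it is disjoint from an arc joining any prescribed pair of boundary circles of that region. Moreover, two arcs joining the same two distinct boundary circles are connected by a sequence of successively disjoint such arcs. To see this, follow one arc until it first meets the other, continue along the other, and induct on the intersection number.

So let $e,e'$ be disjoint, and let $z'$ be the result of both surgeries. Three cases are immediate by induction.

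1. The arcs join different pairs of components. Then $z'$ is a merge of both $z_e$ and $z_{e'}$.
2. They join the same pair on opposite sides. Then $z_e$ and $z_{e'}$ differ by a slide.
3. They join the same pair on the same side, and $z'$ has $r-1$ components. Then $z'$ is a slide of both $z_e$ and $z_{e'}$.

In the remaining case, say with both arcs positive, $z'$ has $r$ components. The two old and two new components bound a four-holed sphere $W$. The cycles $z_e,z_{e'}$ are positive merges of $z$ and negative merges of $z'$, along arcs in $W$. Cases 1 and 2, applied to $z$ or to $z'$, give:

> $(*)$ If outside $W$ there is a negative merge of $z$ or a positive merge of $z'$, then $[z_e]=[z_{e'}]$.

If there is no such merge, every region of $N\setminus(z\cup z')$ other than $W$ has at most two boundary circles. Since $\chi(N)\le-3<\chi(W)$, one of these regions contains a Möbius band or a one-holed torus $Z$.

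Slide $z$ repeatedly over $Z$, using bands that miss $e\cup e'$, until $Z$ lies next to $e$. By induction this changes neither $[z_e]$ nor $[z_{e'}]$. Let $e''$ run parallel to $e$, with a detour along a nonseparating arc of $Z$. Some closed curve $\gamma\subset Z$ meets $e''$ once and misses $z\cup e\cup e'$.

Consider the pair $(e,e'')$. Either case 3 applies, or the two edges of the band along $e''$ lie on different components of the doubly surgered cycle. In the latter event $\gamma$ supplies a positive merge of that cycle, and $(*)$ applies. Hence $[z_e]=[z_{e''}]$. In the same way $[z_{e'}]=[z_{e''}]$. This proves (a).

Births also preserve $[z]$. First merge the original components into one nonseparating curve, and then absorb the small circle from the appropriate side. Thus $[z]$ is the same for all cycles. ∎

**Corollary 5.2.** *If $\phi$ is ordinary, the stabilizer of $\ker\phi$ in $\mathcal M$ is f.g.*

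*Proof.* It acts on the connected graph $\mathcal C_\phi$ with f.g. vertex stabilizers. By the classification of surfaces, there are finitely many orbits of vertices and edges. ∎

## 6. Unipotent groups are good

**Proposition 6.1.** *Every unipotent subgroup of $GL(V)$ is good.*

*Proof.* Such a subgroup is upper unitriangular in some basis. The unitriangular group is built by adjoining elementary matrices one at a time, each normalizing the group already built. By Lemma 3.1(4), it suffices to show that $\langle u\rangle$ is good when
$$u(x)=x+\phi(x)w,\qquad\phi\text{ primitive},\quad0\neq w\in\ker\phi.$$

We may assume that $\phi$ is ordinary. If it is not, extend it to a basis $\phi,\phi',\dots$ of the annihilator of $w$. Both $\phi'$ and $\phi-\phi'$ are ordinary, and $u$ is the product of the two corresponding commuting transvections.

Let $\mathcal U$ be the set of $s\in\mathcal M$ for which $\rho(s)$ is a nonzero power of $u$. For $s,t\in\mathcal U$, write $s\approx t$ if $\{s^{im}t^{-jm}:m\in\mathbb Z\}$ is small for some nonzero $i,j$. This is an equivalence relation. It holds whenever nonzero powers of $s$ and $t$ lie in a common thin subgroup.

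*Step 1: each vertex $c$ of $\mathcal C_\phi$ determines an equivalence class.* Let $\mu$ be a one-sided curve disjoint from $c$. Sliding $c$ over a Möbius neighbourhood of $\mu$ gives a curve $d$, dual to $\phi$, with $[d]=\pm[c]\pm2[\mu]$. We have $T_d\in\mathcal F_c$, because $d$ bounds a Möbius band in $\widehat S$.

One-sided curves span the rational homology of any connected nonorientable surface. Hence some product $s_c$ of powers of $T_c$ and of such twists $T_d$ lies in $\mathcal U\cap\mathcal F_c$.

Every $s\in\mathcal U\cap\mathcal M_c$ satisfies $s\approx s_c$. Indeed, choose nonzero $i,j$ with $f=s^is_c^{-j}\in\mathcal J$. Then $s^i$ and $s_c^j$ lie in $\mathcal F_c\langle f\rangle$, which is thin by Proposition 4.1.

*Step 2: $s_c\approx s_{c'}$ for adjacent $c,c'$.* The two curves cut $N$ into subsurfaces $W,W'$, each with two boundary circles. At least one, say $W'$, is nonorientable.

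Suppose that both are nonorientable. Cut them further into copies of $N_1^2$. This gives a cyclic chain of disjoint curves dual to $\phi$ that includes $c$ and $c'$. The rational homology of $N_1^2$ is spanned by its boundary, so these curves span $\ker\phi\otimes\mathbb Q$. Some product of their twists therefore lies in $\mathcal U\cap\mathcal M_c\cap\mathcal M_{c'}$, and Step 1 applies.

Now suppose that $W$ is orientable of genus $h\ge1$, and let $h'$ be the genus of $W'$.

- If $h'\ge2$, insert a curve dual to $\phi$ that splits $W'$ into two nonorientable pieces. Apply the previous paragraph twice.
- If $h'=1$ and $h\ge2$, insert a curve dual to $\phi$ that splits $W$ into two pieces of positive genus. Apply the case $h'\ge2$ twice.

There remains $h=h'=1$, so $g=5$. Here $H_1(W;\mathbb Q)=\ker\phi\otimes\mathbb Q$. Choose a nonseparating curve $a\subset W$ such that $w\in\mathbb Q[a]+\mathbb Q[c]$.

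The surface $N\setminus(a\cup c)$ is connected and nonorientable. So the construction of Step 1 can be carried out away from $a$, and gives $s\in\mathcal U\cap\mathcal M_c\cap\mathcal M_a$. Likewise we get $s'\in\mathcal U\cap\mathcal M_{c'}\cap\mathcal M_a$.

Cutting along $a$ and capping gives $N_3$. If $\psi$ is dual to $a$, then $H_1(N_3;\mathbb Q)=(\ker\psi/\mathbb Z[a])\otimes\mathbb Q$. By (F1), $\mathcal M(N_3)$ acts faithfully on this space, so $\mathcal M_a\cap\mathcal J\subset\mathcal F_a$. Thus $\mathcal M_a$ is thin, and $s_c\approx s\approx s'\approx s_{c'}$.

*Step 3.* Fix $c$, put $s=s_c$, and let $f\in\mathcal J$. Steps 1 and 2 and Proposition 5.1 give $fsf^{-1}\approx s_{f(c)}\approx s$. So $\{s^{im}fs^{-im}f^{-1}:m\in\mathbb Z\}$ is small for some $i\neq0$.

It follows that $f^{\langle s^i\rangle}$ is small. Then so is $f^{\langle s\rangle}$, which is a finite union of conjugates of that set. Since $\langle s\rangle\cap\mathcal J=1$, parts (3) and (1) of Lemma 3.1 show that $\langle u\rangle$ is good. ∎

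## 7. The normality argument

Let $a=\alpha_{\{g-1,g\}}$ and $b=\alpha_{\{g-2,g-1\}}$. A regular neighbourhood $R$ of $a\cup b$ is a one-holed torus. Let $H\le\mathcal M$ be the f.g. subgroup of classes supported outside $R$.

We have $V=V'\oplus H_1(R)$, where $V'=H_1(N_k)/\text{torsion}$ has rank $n-2$. By (F1), $\rho(H)$ has finite index in $GL(V')\times1$.

**Proposition 7.1.** *The group $\rho(H)$ is good.*

*Proof.* Consider the subgroup
$$D=\{f\in\mathcal J:\ f^H\text{ is small}\}.$$
We show that $D$ is normal in $\mathcal M$. Clearly $H$ normalizes it.

The pushing group $\mathcal F_a$ is normalized by $H$. It is tame by Proposition 6.1 and Lemma 3.1(2). For $p\in\mathcal F_a$ and $f\in D$, the set
$$(pfp^{-1})^H\subset(f^H)^{\mathcal F_a}$$
is therefore small. So $\mathcal F_a$ normalizes $D$.

Since $\mathcal M(N_k^1)\to\mathcal M(N_k)$ is onto, we have $\mathcal M_a=\mathcal F_aH$. Thus $\mathcal M_a$ normalizes $D$, and by symmetry so does $\mathcal M_b$.

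Every generator in (F2) lies in $\mathcal M_a$, except for $T_b$ and, when $g=5$, the twist about $\alpha_{\{1,2,3,4\}}$. These exceptions lie in $\mathcal M_b$. Hence $D\trianglelefteq\mathcal M$.

The group $\mathcal F_a\cap\mathcal J$ is small and $H$-invariant, so it lies in $D$. Each generator in (F3) is conjugate into this group. Indeed, its Klein bottle or two-holed torus contains a two-sided curve that does not separate that subsurface. This curve is ordinary in $N$, so we may move it to $a$. Cutting along $a$ and capping turns the subsurface into a disc or an annulus, and the generator becomes trivial. Therefore $\mathcal I\le D$.

Finally, $H/(H\cap\mathcal I)$ is finitely presented, since it maps onto $\rho(H)$ with finite kernel. So $H\cap\mathcal I=\langle X^H\rangle$ for some finite $X\subset\mathcal I$. This group is small, so $H$ is thin. Apply Lemma 3.1(3). ∎

**Corollary 7.2.** *Consider a flag in $V_{\mathbb Q}$ whose successive quotients have dimensions $n-2,1,1$ in some order. Its stabilizer in $GL(V)$ is good.*

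*Proof.* For a splitting $V_{\mathbb Q}=E\oplus C$ with $\dim C=2$, let $A(E,C)\le GL(V)$ be the subgroup preserving $E$ and fixing $C$ pointwise. Its restriction to $E$ contains a congruence subgroup of $GL(E\cap V)$. By Proposition 7.1, one of these groups is good.

Suppose $A(E,C)$ is good. Consider the group preserving $E$ and acting trivially on $V_{\mathbb Q}/E$. Up to finite index, it is the product of $A(E,C)$ and a normal unipotent subgroup. It is good by Proposition 6.1 and Lemma 3.1. So $A(E,C')$ is good for every complement $C'$ of $E$.

The same argument applies to the pointwise stabilizer of $C$. So $A(E',C)$ is good for every complement $E'$ of $C$. Any two subspaces $E,E'$ of codimension 2 have a common complement. Hence every $A(E,C)$ is good.

Up to finite index, the stabilizer of the flag is again the product of some $A(E,C)$ and a normal unipotent subgroup. ∎

## 8. A Euclidean algorithm with crosscap slides

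Let $\sigma_0=(\alpha_1,\dots,\alpha_k)$, and let $L\subset V$ be the span of these curves. Then $L=\ker\phi$, where $\phi$ is the ordinary class dual to $\alpha_{\{g-1,g\}}$.

A *frame* is an image $\sigma=(\mu_1,\dots,\mu_k)$ of $\sigma_0$ under a mapping class, regarded as an ordered tuple of unoriented isotopy classes. Blowing down its crosscaps gives a Klein bottle with marked points $1,\dots,k$. An orientation of $\mu_i$ corresponds to a local orientation at the point $i$.

Let $e$ be an arc from $i$ to $l\neq i$ that avoids the other marked points. A disc around $e$ blows up to a one-holed Klein bottle $K_e$. Let $Y_e$ be the crosscap slide in $K_e$ that pushes $\mu_i$ through $\mu_l$.

In the frame, $Y_e$ changes only $\mu_l$. It replaces $\mu_l$ by its band sum along $e$ with the boundary of a Möbius neighbourhood of $\mu_i$. Its square is the twist about $\partial K_e$, which fixes the frame. If the local orientations agree along $e$, then $Y_e$ acts by
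$$[\mu_i]\mapsto-[\mu_i],\qquad[\mu_l]\mapsto[\mu_l]+2[\mu_i].\tag{1}$$

Let $G_0$ be the stabilizer of $\sigma_0$. It is f.g., being the image of the pure mapping class group of the marked Klein bottle under the blowup homomorphism of [Sz, §2].

Let $G$ be generated by $G_0$ and all the slides $Y_e$ of $\sigma_0$. There are finitely many $G_0$-orbits of arcs, so $G$ is f.g. It preserves $L$. By (1) and (F1), it acts on $L$ as the level 2 congruence subgroup $\Delta\le GL(L)$.

**Proposition 8.1.** *The group $G$ is thin.*

The proof occupies the rest of this section.

### Heights and walls

Let $\Gamma$ be the connected graph with vertex set $G\sigma_0$ and with edges joining $\sigma$ to each $Y_e\sigma$. Fix $v=[\alpha_1]$. At a vertex $\sigma$, orient the curves so that
$$v=\sum v_i[\mu_i],\qquad v_i\ge0.$$
The *height* of $\sigma$ is $\sum v_i$. An arc is *coherent* if the local orientations agree along it.

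A slide from $i$ to $l$ changes only the coordinate $v_i$. The new value is $|v_i-2v_l|$ for a coherent arc, and $v_i+2v_l$ otherwise. So the slide lowers the height exactly when the arc is coherent and $v_i>v_l>0$.

The coordinates are coprime, $v_1$ is odd, and the others are even. Hence a vertex either has a lower neighbour or has height 1. In the latter case $[\mu_1]=v$, and we call the vertex *terminal*. A *descent* is a path of strictly decreasing height that ends at a terminal vertex.

Let $\beta_1,\dots,\beta_k$ be the coordinate functions on $L$ for the basis $[\mu_1],\dots,[\mu_k]$. The *walls* of $\sigma$ are the hyperplanes $\beta_i=0$ and $\beta_i=\pm\beta_j$ for $i\ne j$.

A *star move* performs the above band sums simultaneously along several arcs. The arcs must run from distinct points to one point $l$ and be disjoint except at $l$. A star move is a succession of slides.

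For a hyperplane $\Pi\subset L$ containing $v$, let $\Gamma_\Pi$ be the following graph. Its vertices are the vertices of $\Gamma$ having $\Pi$ as a wall, and its edges are the star moves between them. Let $\sim$ be the equivalence relation on terminal vertices generated by lying in a common component of some $\Gamma_\Pi$.

**Lemma 8.2.** *Every vertex of $\Gamma_\Pi$ has a descent ending in the same component of $\Gamma_\Pi$.*

*Proof.* At a nonterminal vertex, let $v_l$ be the least positive coordinate. Perform a star move along coherent arcs to $l$ from all points $i$ with $v_i>v_l$. Each of its slides lowers the height.

The move replaces $\beta_i$ by $\beta_i-2\beta_l$ for those $i$, and keeps the other $\beta_j$. Indices with equal coordinates are treated alike, and those with zero coordinate are untouched. So every wall containing $v$ remains a wall. Now repeat. ∎

**Lemma 8.3.** *Fix a frame and a marked point $o$. Form a graph from the coherent arcs ending at $o$, joining two arcs if they start at different points and meet only at $o$. This graph is connected.*

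*Proof.* Let $M$ be the group of mapping classes of the Klein bottle that fix the marked points and their local orientations. Choose distinct points $i,j\ne o$. The group $M$ acts transitively on coherent arcs from $i$ to $o$. Every other vertex is adjacent to such an arc. So it suffices to show that $M$ preserves one component.

Choose coherent arcs $e_1,e_2$ from $j$ to $o$ whose union is a nonseparating two-sided curve. Choose a coherent arc $e$ from $i$ to $o$ meeting that curve only at $o$. Such a configuration exists because mapping classes can reverse the local orientations independently.

Let $M'\le M$ be the stabilizer of the component containing $e,e_1,e_2$. It contains the stabilizer of each of these arcs.

By the Birman sequence, $M=F\cdot\operatorname{Stab}(e)$, where $F$ consists of the pushes of $i$ along two-sided loops. We have $F=\pi_1(\Theta)$, where $\Theta$ is the covering torus minus the lifts of the marked points other than $i$. Lift the three arcs to arcs $\tilde e,\tilde e_1,\tilde e_2$ with a common end $\tilde o$. Take the other end of $\tilde e$ as base point, and let $\iota$ be the deck involution.

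For $m=1,2$, pushes along loops missing $\tilde e_m\cup\iota\tilde e_m$ fix $e_m$. The push that follows $\tilde e$, circles $\tilde o$ and returns fixes $e$. Together these generate $\pi_1(\Theta\setminus\iota\tilde e_m)$, so this group lies in $M'$.

The complement of $\iota\tilde e_1\cup\iota\tilde e_2$ is connected. By van Kampen's theorem $F\le M'$, so $M'=M$. ∎

**Lemma 8.4.** *All terminal vertices are equivalent under $\sim$.*

*Proof.* We show by induction on height that all descents from a vertex $\sigma$ end in a single class, denoted $[\sigma]$. We must show that all lower neighbours of $\sigma$ have the same class.

Suppose that some coordinate is zero, or that the least coordinate occurs twice. This gives a wall $\Pi\ni v$ defined by coordinate functions that no height-lowering slide changes. All lower neighbours then lie in one component of $\Gamma_\Pi$, and Lemma 8.2 applies.

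Otherwise there is a unique least coordinate $v_o$, and it is positive. Every coherent arc ending at $o$ gives a lower neighbour. Two such arcs that are adjacent in Lemma 8.3 give vertices with a common lower neighbour, obtained by performing both band sums. So all these arcs give the same class.

It remains to treat a coherent arc $e$ from $i$ to $l$ with $v_i>v_l>v_o$. Choose a coherent arc $e'$ from $l$ to $o$ that meets $e$ only at $l$. Put $\sigma_1=Y_{e'}\sigma$.

Let $\sigma_2$ be obtained from $\sigma$ by taking the band sum of $\mu_o$ with $\partial K_e$ along $e'$. This is the star move along $e'$ and an arc from $i$ running beside $e\cup e'$. So $\sigma_2$ is adjacent to $\sigma_1$. The new curve misses $K_e$, so $Y_e$ is also a slide of $\sigma_2$.

We obtain the following path in $\Gamma$. Coordinates are listed up to sign, and those not listed are unchanged.

| vertex | coordinate $l$ | coordinate $i$ |
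|---|---|---|
| $\sigma_1$ | $v_l-2v_o$ | $v_i$ |
| $\sigma_2$ | $v_l-2v_o$ | $v_i-2v_o$ |
| $Y_e\sigma_2$ | $v_l-2v_o$ | $v_i-2(v_l-v_o)$ |
| $Y_e\sigma_1$ | $v_l-2v_o$ | $v_i-2v_l$ |
| $Y_e\sigma$ | $v_l$ | $v_i-2v_l$ |

All five vertices are lower than $\sigma$.

Adjacent vertices whose classes are already defined have the same class. This is clear if their heights differ. If a slide from $i$ to $l$ preserves height, then either $v_l=0$, or the arc is coherent and $v_i=v_l$. The slide preserves the wall $\beta_l=0$ or $\beta_i=\beta_l$ respectively, and Lemma 8.2 applies.

Hence $[Y_e\sigma]=[\sigma_1]$, which completes the induction. The class is constant along every edge of the connected graph $\Gamma$, and the lemma follows. ∎

### Proof of Proposition 8.1

Let $G_v$ be the stabilizer of $\{\pm v\}$ in $G$. The terminal vertices form the orbit $G_v\sigma_0$.

For each of the finitely many walls $\Pi\ni v$ of $\sigma_0$, let $C_\Pi$ be the component of $\sigma_0$ in $\Gamma_\Pi$. By Lemma 8.4, $G_v$ is generated by the sets
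$$X_\Pi=\{h\in G_v:\ h\sigma_0\in C_\Pi\}.$$

Fix $\Pi$, and let $P\le G$ be the subgroup preserving $\Pi$ and $C_\Pi$. Each frame has finitely many walls, and it has finitely many star moves up to its stabilizer. So $P$ acts on $C_\Pi$ with finitely many orbits of vertices and edges. Its vertex stabilizers have finite index in conjugates of $G_0$. Therefore $P$ is f.g.

An element carrying one terminal vertex to another preserves $\pm v$. Hence $X_\Pi$ lies in finitely many double cosets $(P\cap G_v)hG_0$ with $h\in G_v$.

The stabilizer of $(\pm v,\Pi,L)$ in $\rho(\mathcal M)$ is f.g., since it has finite index in an integral block triangular group. Choose a f.g. subgroup $P_1\le\mathcal M$ mapping onto it. The group $\langle P,P_1\rangle$ preserves the flag $\Pi\subset L$, so it is thin by Corollary 7.2. Moreover,
$$P\cap G_v\subset\big(\langle P,P_1\rangle\cap\mathcal J\big)P_1.$$

Thus each $X_\Pi$ lies in a f.g. subgroup of $\mathcal M$ preserving the flag $\mathbb Zv\subset L$. The same is then true of $G_v$, so $G_v$ is thin by Corollary 7.2. Since $G\cap\mathcal J\subset G_v$, the group $G$ is thin. ∎

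## 9. Finite generation for $g\ge5$

We first show that $G$ is tame. By Bézout's identity and row reduction, $SL(L)$ is a product $S_1\cdots S_r$ of finitely many coordinate copies of $SL_2(\mathbb Z)$. Each $S_j$ fixes a nonzero vector, because $k\ge3$.

Split each $S_j$ into cosets of $S_j\cap\Delta$, and move the coset representatives to the right. Since $\Delta$ is normal in $GL(L)$, this writes $\Delta$ as a finite union of sets $\Delta_1\cdots\Delta_r\delta$. Here $\delta\in\Delta$, and each $\Delta_j\le\Delta$ is f.g. and fixes a nonzero vector of $L$.

Lift each $\Delta_j$ to a f.g. subgroup $G_j\le G$. It is tame by Corollary 7.2 and Lemma 3.1(2). The kernel of $\rho(G)\to\Delta$ is f.g. and virtually unipotent, so it also has a tame f.g. lift $P\le G$.

Hence $G$ is a finite union of sets
$$(G\cap\mathcal J)\,P\,G_1\cdots G_r\,h,\qquad h\in G.$$
The first factor is small by Proposition 8.1. So $G$ is tame.

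By Lemma 3.1(3), $\rho(G)$ is good. Let $U=\{x\mapsto x+\phi(x)w:w\in L\}$. The group $\rho(G)U$ is good by Proposition 6.1 and Lemma 3.1(4). It has finite index in the stabilizer of $L$ in $GL(V)$, so that stabilizer is good.

The stabilizer of $L$ in $\mathcal M$ is f.g. by Corollary 5.2, and is therefore thin. It contains $\mathcal J$. Hence $\mathcal J$ is f.g., and so is $\mathcal I(N_g)$. ∎

## 10. Genus four

We adapt the treatment of the orientable genus 2 surface by Bestvina, Bux and Margalit [BBM].

Let $\Sigma$ be a closed orientable surface of genus at least 2, and let $0\ne x\in H_1(\Sigma;\mathbb Z)$. Their *complex of cycles* $\mathcal B_x$ is a finite-dimensional polyhedral complex. Its vertices are the positively weighted oriented multicurves that represent $x$ and have homologically independent components. Each cell is the convex hull of the vertices supported in one oriented multicurve. The complex is contractible [BBM, Theorem E].

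**A tree.** Let $N=N_4$, and let $\Sigma\to N$ be the orientation cover, with deck involution $\iota$. Let $\phi_1,\phi_2$ be dual to $a_1=\alpha_{\{1,2\}}$ and $a_2=\alpha_{\{3,4\}}$. These classes are part of a basis of $V^*$.

Let $x$ be Poincaré dual to the pullback of $\phi_1$. Then $z\mapsto-\iota z$ is an involution of $\mathcal B_x$ that is affine on cells. By Smith theory, its fixed set $\mathcal T$ is nonempty and $\mathbb F_2$-acyclic.

Realize curves as geodesics for a hyperbolic metric lifted from $N$. No component of the support of a point of $\mathcal T$ is $\iota$-invariant, because a free involution of a circle preserves its orientation. So a point of $\mathcal T$ is a positively weighted cooriented multicurve on $N$, dual to $\phi_1$.

If such a multicurve has $r$ complementary regions, its weightings dual to $\phi_1$ form a set of dimension at most $r-1$. Each region has negative Euler characteristic, and $\chi(N)=-2$, so $r\le2$. Thus $\mathcal T$ is an acyclic graph, that is, a tree.

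The group $\mathcal I(N_4)$ acts on $\mathcal T$ and preserves total weight. Suppose it is f.g. Take a finite subtree containing a vertex and its images under the generators. The translates of this subtree form an invariant subtree $\mathcal T_0$ on which total weight is bounded.

**Twists whose fixed points have large weight.** Let $\delta$ be the curve that separates $N$ into two one-holed Klein bottles containing $a_1$ and $a_2$. For $m\ge1$, use (F1) to choose $h_m\in\mathcal M$ carrying $\phi_1+2m\phi_2$ to $\phi_1$.

The weighted multicurve $z_m=h_m(a_1+2ma_2)$ is a point of $\mathcal T$. Indeed, no nontrivial nonnegative combination of its lifted components is null-homologous, as one sees by averaging under the involution. So the nonnegative weightings of these components that represent $x$ form a compact polytope, which is a cell of $\mathcal B_x$.

The twist $f_m=T_{h_m(\delta)}$ lies in $\mathcal I(N_4)$ and fixes $z_m$. Any point fixed by $f_m$ has support that does not cross $h_m(\delta)$.

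In a one-holed Klein bottle, the only two-sided curves bounding neither a disc nor a Möbius band are the boundary and one nonseparating curve. So the support lies in $h_m(a_1\cup a_2\cup\delta)$. Since $\delta$ is dual to zero, every fixed point of $f_m$ has total weight at least $2m+1$.

On the other hand, $f_m$ fixes the point of $\mathcal T_0$ nearest to $z_m$. For large $m$ this contradicts the bound on $\mathcal T_0$. Hence $\mathcal I(N_4)$ is not finitely generated. ∎
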